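# Non-uniqueness of large BV solutions to the compressible Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Small BV solutions of the one-dimensional full Euler system are unique, and Hölder stable within a large class of entropy solutions. We show that smallness cannot be dropped. For every polytropic ideal gas with adiabatic exponent close enough to $1$, we construct BV initial data, away from vacuum, with two different BV entropy solutions. Each solution has two Lax shocks and one contact discontinuity, and is $C^1$ elsewhere. The initial pressure and velocity are piecewise constant, and the initial density is a small BV perturbation of a piecewise constant function. The non-uniqueness comes from acoustic pulses trapped between the shocks. No convex integration and no external force is used.

## 1. Introduction

We study the compressible Euler equations for a polytropic ideal gas, in Lagrangian coordinates:
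$$\tau_t-w_x=0,\qquad w_t+p_x=0,\qquad \big(\tfrac12w^2+\mathcal E\big)_t+(wp)_x=0,\qquad \mathcal E=\frac{p\tau}{\gamma-1}. \tag{1.1}$$
Here $\tau$ is the specific volume, $w$ the velocity, $p$ the pressure, and $\gamma>1$. An *entropy solution* is a bounded weak solution, with $\tau$ and $p$ bounded away from $0$, such that $\partial_t\ln(p\tau^\gamma)\ge0$. Away from vacuum the problem is equivalent to its Eulerian form [W].

For data of small total variation, solutions exist globally [G], depend Lipschitz continuously on the data in $L^1$ [BLY], and are unique among small BV entropy solutions [BG, BD]. The $L^2$ theory [CKV1, CKV2, CFK1] extends uniqueness to the class $\mathcal S_{\rm weak}$ of entropy solutions with strong traces on Lipschitz curves. This class contains every entropy solution in $L^\infty_tBV_x$. Our starting point is the following result of Chen, Faile and Krupa.

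**Theorem 1** (weak-BV stability, a summary of [CFK2]). *Let $v$ be the entropy solution of (1.1) with data of sufficiently small total variation, and let $u\in\mathcal S_{\rm weak}$. Then, locally in space and time,*
$$\|u(\cdot,t)-v(\cdot,t)\|_{L^2}\le C\,\|u(\cdot,0)-v(\cdot,0)\|_{L^2}^{1/2}.$$

The weak-strong principle of Dafermos and DiPerna needs no smallness, so it is natural to ask whether $v$ may be an arbitrary BV solution. Uniqueness for large data was singled out as a major open question in [LT]. It is known for Riemann data [CFL] and for the isothermal system [Ch]. Local existence and uniqueness for large BV data are known under linearized stability conditions at the large jumps [Sch, BC, L1, L2]. These conditions can fail for (1.1) when $\gamma$ is near $1$.

The counterexamples to uniqueness that we know from the literature are of a different nature. They use several space dimensions [CDK], equations of state for which the Riemann problem has several solutions [Sm], or one-dimensional convex integration. The solutions in [CVY] come with no entropy condition. Those in [K] solve a $p$-system with non-convex pressure and have no strong traces.

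We show that uniqueness fails for (1.1) itself, among piecewise $C^1$ solutions of bounded variation.

**Theorem 2** (non-uniqueness for full Euler). *There is $\gamma_0>1$ such that for each $\gamma\in(1,\gamma_0)$ there are constants $\tau_\pm,p_0>0$ and $w_\pm$ with the following property. For every $\epsilon_0>0$ there are $T>0$ and a function $\tau^0$ such that:*

1. *On each half-line $\pm x>0$, the function $\tau^0$ is $C^1$, uniformly $\frac12$-Hölder, and satisfies $\sup|\tau^0-\tau_\pm|+\mathrm{TV}(\tau^0)\le\epsilon_0$.*
2. *The initial data $(\tau,w,p)=(\tau^0(x),w_\pm,p_0)$ for $\pm x>0$ have two entropy solutions $u,v\in L^\infty(0,T;BV(\mathbb R))$. They differ on $\mathbb R\times(0,t)$ for every $t\in(0,T)$.*
3. *Each solution has a Lax $1$-shock, a contact discontinuity at $x=0$, and a Lax $3$-shock, all issuing from the origin. It is $C^1$ off these three curves.*

Consequently, for these $\gamma$, Theorem 1 does not extend to all BV solutions $v$, with any modulus of continuity. Neither the entropy inequality nor the Lax or Liu condition selects one solution. Krupa [K] asks for a one-dimensional system in which some data give uniqueness and others do not, among solutions of equal regularity. By Theorems 1 and 2, (1.1) is such a system in the class BV.

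Our $\gamma_0$ is not explicit, and the shocks are strong. We make no claim for $\gamma=7/5$ or $5/3$. In view of [Sch, L2], some restriction on $\gamma$ is to be expected.

The idea of the proof is as follows. A sound pulse between the two shocks returns to the contact at a geometric sequence of times, and for $\gamma$ near $1$ it loses little at each reflection. Thin layers in the initial density, when swept by the shocks, inject new pulses at these times. The pulses steepen according to Burgers' equation and are mixed by the contact. We find two orbits of this forced recursion with nearly the same forcing, one of which is stable in $H^2$. We make the other orbit exact by *defining* the initial density from it. We then correct the stable orbit by a fixed point argument.

Several ingredients have precedents. Letting one solution define the forcing is in the spirit of Vishik [V], although here the forcing is part of the initial data. The Burgers approximation is that of weakly nonlinear geometric optics [HK]. We use $x$ as the evolution variable, as do Temple and Young [TY], and an integrating factor of Lax [Lax]. The role of repeated reflections between large waves goes back to Schochet [Sch].

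**Notation.** We set
$$\beta=\frac{\gamma-1}{\gamma+1},\quad \alpha=\frac{\gamma+1}{2\gamma},\quad M=\sqrt{\frac{\gamma-1}{\gamma}},\quad \rho=\frac{1+M}{1-M},\quad \delta=\rho-1,\quad \ell=\ln\rho,\quad\theta=\frac{\alpha M}{1-M}.$$
Thus $\delta\to0$ as $\gamma\to1$. A second parameter $\varepsilon$ is chosen after $\gamma$, and $o(1)$ refers to $\varepsilon\to0$ with $\gamma$ fixed. Products, squares and compositions of $\mathbb R^2$-valued functions are taken componentwise.

## 2. Reflection at a shock and at a contact

Put $p_0=\beta$ and $w_0=-(1-\beta)/M$. We first work in $x>0$. Let a shock $t=H(x)$, with $H(0)=0$, run into the stationary solution $(\tau_0(x),w_0,p_0)$. If $(\tau,w,p)$ is the state behind the shock, the Rankine–Hugoniot conditions are
$$H'=\frac{w-w_0}{p-p_0},\qquad \tau=\frac{p_0+\beta p}{1-\beta}(H')^2,\qquad \tau_0=\frac{p+\beta p_0}{1-\beta}(H')^2. \tag{2.1}$$
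We read (2.1) as defining $H'$, $\tau$ and $\tau_0$ in terms of $(p,w)$. At $(p,w)=(1,0)$ it gives $H'=1/M$ and $\tau=\gamma$, so the sound speed behind the shock is $1$. Let $\bar\tau_0$ be the corresponding value of $\tau_0$. For $(p,w)$ near $(1,0)$ we have $p>p_0$, so the shock is a Lax shock and increases the entropy.

Behind the shock the entropy is independent of time, and we write $\tau=\gamma\kappa(x)^2p^{-1/\gamma}$. Set
$$\Pi=\int_1^p r^{-\alpha}dr,\qquad z_\pm=\tfrac12(\Pi\pm w/\kappa),\qquad \Lambda=p^{-\alpha}.$$
We regard $\Lambda$ as a function of $\Pi=z_++z_-$, so $\Lambda(0)=1$ and $\Lambda'(0)=-\alpha$. System (1.1) becomes
$$(\partial_x\pm\kappa\Lambda\,\partial_t)z_\pm=\frac{\kappa'}{\kappa}\,\omega_\pm,\qquad \omega_\pm=\mp\tfrac12(z_+-z_-). \tag{2.2}$$
The wave $z_+$ travels towards the shock, and $z_-$ travels towards $x=0$.

On the shock, $\kappa$ is a smooth function of $(p,w)$. Hence $(p,w)\mapsto z$ is a local diffeomorphism there, with $dz_\pm=\frac12(dp\pm dw)$ at $(1,0)$. Writing $z^{\rm sh}(x)=z(x,H(x))$, the first two relations in (2.1) take the form
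$$\kappa=\mathcal K(z^{\rm sh}),\qquad H'=\mathcal H(z^{\rm sh}),\qquad \mathcal K(0)=1,\quad\mathcal H(0)=1/M, \tag{2.3}$$
with $\mathcal K$ and $\mathcal H$ smooth. A *half solution* is a small solution of (2.2)–(2.3) in the wedge $\{x\ge0,\ t\ge H(x)\}$. It determines the upstream volume $\tau_0(x)$ through (2.1).

**Lemma 2.1.** *We have $\tau_0=\bar\tau_0\exp(-c_0\,\mathcal G(z^{\rm sh}))$, where $c_0>0$, $\mathcal G$ is smooth, and*
$$\mathcal G(z)=z_-+Rz_++O(|z|^2),\qquad R=1-2\delta+O(\delta^2).$$

*Proof.* At $(p,w)=(1,0)$, (2.1) gives
$$d\ln\tau_0=-\frac{2}{1-\beta}(b\,dp-M\,dw),\qquad b=1-\frac{1-\beta}{2(1+\beta^2)}=\frac12+O(M^2).$$
Also $b\,dp-M\,dw=(b+M)dz_-+(b-M)dz_+$. So $R=\frac{b-M}{b+M}=1-4M+O(M^2)$, while $\delta=2M+O(M^2)$. ∎

Take two half solutions, indexed by $j=1,2$, with $\kappa^j(0)=1$. The symmetries of (1.1) allow us to glue them by setting
$$(\tau,w,p)(x,t)=\begin{cases}(\tau^1,-w^1,p^1)(-x,t),&x<0,\\ (4\tau^2,2w^2,p^2)(2x,t),&x>0.\end{cases} \tag{2.4}$$
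The line $x=0$ is a contact discontinuity exactly when $p^1=p^2$ and $w^1+2w^2=0$ there. With $z_\pm=(z_\pm^1,z_\pm^2)$, this means
$$z_+(0,t)=\mathsf T z_-(0,t),\qquad \mathsf T=\frac13\begin{pmatrix}-1&4\\2&1\end{pmatrix}. \tag{2.5}$$
We give $\mathbb R^2$ the norm $|y|^2=(y^1)^2+2(y^2)^2$. Then $\mathsf T$ is an orthogonal reflection:
$$\mathsf T\mathbf 1=\mathbf 1,\qquad \mathsf T\mathbf n=-\mathbf n,\qquad\text{where }\mathbf 1=(1,1),\ \mathbf n=(2,-1).$$

## 3. Transit of pulses between the contact and a shock

In this section $\gamma$ is fixed, and constants may depend on it. Our pulses have amplitude and width about $\varepsilon(s):=\varepsilon e^s$ in the variable $s=\ln t$. For a function $g$ on an interval of the $s$-axis, define
$$\|g\|_*=\sup_{s_0}\sum_{m=0}^2\varepsilon(s_0)^{m-3/2}\|g^{(m)}\|_{L^2(s_0,s_0+1)},\qquad
\langle g\rangle=\sup|g|+\sup_{s_0}\varepsilon(s_0)^{1/2}\|g'\|_{L^2(s_0,s_0+1)}.$$
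Functions of a positive variable $t$, $x$ or $y$ are measured as functions of its logarithm. Only values of $s$ bounded above will play a role. The Sobolev and Cauchy–Schwarz inequalities give
$$|g|\le C\varepsilon(s)\|g\|_*,\quad \langle g'\rangle\le C\|g\|_*,\quad \int|g'|\,ds\le C\sqrt\varepsilon\,\|g\|_*,\quad \int_{-\infty}^s|g|e^{s'}ds'\le C\varepsilon(s)^{3/2}e^s\|g\|_*. \tag{3.1}$$
We also use three elementary facts.

- $\langle fg\rangle\le C\langle f\rangle\langle g\rangle$.
- If $|g|\le C\varepsilon$ and $|g'|\le C$, then $\langle g\rangle\le C\sqrt\varepsilon$.
- If $|Y(s)-s|\le C$, $Y'\ge1/C$ and $\langle Y'\rangle\le C$, then composition with $Y$ or $Y^{-1}$ is bounded for both norms.

We call $I$ a *near-identity* if $|I(s)-s|\le C\sqrt\varepsilon\,\varepsilon(s)$ and $\langle I'-1\rangle\le C\sqrt\varepsilon$. Compositions and inverses of near-identities are near-identities. In an identity between functions, $o(1)$ denotes a function whose norm $\|\cdot\|_*$ is $o(1)$.

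Let $\mathcal B_rf=f\circ(\mathrm{id}+rf)^{-1}$ be the classical solution of Burgers' equation at time $r$ with data $f$. On the shock we use the variable $\sigma=\ln\big(\frac{1-M}{M}x\big)$, and we write $\zeta_\pm(\sigma)=-\theta z_\pm^{\rm sh}(x)$.

**Lemma 3.1.** *Fix $A>0$ and let $\varepsilon$ be small. Let $\phi,\psi\in H^2(\mathbb R)$ have compact support in $s\le0$, with $\|\phi\|_*+\|\psi\|_*\le A$ and $|\phi'|,|\psi'|\le\frac12$. Then there is a unique $C^1$ half solution with*
$$-\theta z_-(0,e^s)=\phi(s),\qquad -\theta z_+(0,e^s)=\psi(s).$$
*It satisfies $\sup_x\|z(x,\cdot)\|_*+\|z^{\rm sh}\|_*\le C$, and there are near-identities $I_\pm$ such that*
$$\zeta_+=(\mathcal B_1\psi)\circ I_++o(1),\qquad \zeta_-\circ I_-=(\mathcal B_{-1/\rho}\phi)(\cdot+\ell)+o(1). \tag{3.2}$$
*All bounds depend only on $\gamma$ and $A$. For data supported in a fixed compact set, $\zeta_\pm$ and $I_\pm$ depend continuously on the data in the uniform norm.*

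*Proof.* **Local theory.** We treat $x$ as the evolution variable. The equations are $p_x=-w_t$ and $w_x=-\kappa^2\Lambda^2p_t$, where $\kappa$ and $H'$ depend on the value of $(p,w)$ at the single point $t=H(x)$.

Take smooth data, and extend them to all $t\in\mathbb R$. The usual iteration with frozen coefficients is bounded in $H^m$ for $m\ge2$ and contracts in $H^1$, which controls point values. The characteristic slopes $\pm\kappa\Lambda\approx\pm1$ are smaller than $H'\approx1/M$. So both families leave the wedge through the shock, and the solution in the wedge does not depend on the extension. It can be continued as long as it stays small and Lipschitz.

For Lipschitz solutions, Gronwall's inequality along characteristics gives uniqueness and continuous dependence in the uniform norm. It therefore suffices to prove the stated bounds for smooth data, and then to approximate. The solution vanishes above the $+$ characteristic issuing from $(x,t)=(0,1)$, so we need only consider a bounded region.

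**Bootstrap.** Let $t=Y_\pm(x,y)$ be the characteristic issuing from $(0,y)$. Put $J_\pm=\partial_yY_\pm$ and $\hat z_\pm(x,y)=z_\pm(x,Y_\pm(x,y))$. Assume that, for $0\le x\le\bar x$,
$$J_\pm\ge\tfrac14,\qquad \langle J_\pm(x,\cdot)\rangle\le A_1,\qquad \|z(x,\cdot)\|_*\le A_1,\qquad\|z^{\rm sh}\|_*\le A_1. \tag{3.3}$$
For the moment $C$ may depend on $A_1$, while $C_0$ does not. By (2.3) and (3.1),
$$|z|\le C\varepsilon t,\qquad |t\,\partial_tz|+|x\kappa'|\le C,\qquad \|\kappa-1\|_*+\|H'-1/M\|_*\le C,\qquad\int|\kappa'|\,dx\le C\sqrt\varepsilon .$$
The characteristic $Y_\pm(\cdot,y)$ meets the shock at $x=X_\pm(y)=\frac{My}{1\mp M}(1+O(\varepsilon y))$. Until then $Y_\pm$ is comparable to $y$.

Integrating (2.2) gives
$$\hat z_\pm(x,y)-z_\pm(0,y)=\int_0^x\frac{\kappa'}{\kappa}\,\omega_\pm(x',Y_\pm(x',y))\,dx'. \tag{3.4}$$
By Minkowski's inequality,
$$\|\hat z_\pm(x,\cdot)-z_\pm(0,\cdot)\|_*\le C\sqrt\varepsilon. \tag{3.5}$$

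Next, along $Y_\pm$ we have $\partial_x\ln J_\pm=\pm\kappa\Lambda'(\partial_tz_++\partial_tz_-)$. Since $\omega_++\omega_-=0$, (2.2) shows that the derivative of $\Pi$ along $Y_\pm$ is $\pm2\kappa\Lambda\,\partial_tz_\mp$. This eliminates $\partial_tz_\mp$, and we obtain
$$J_\pm(x,y)=\Lambda^{1/2}\Big[\Lambda(\Pi(0,y))^{-1/2}\pm\int_0^x\kappa\Lambda'\Lambda^{-1/2}\,\partial_y\hat z_\pm\,dx'\Big], \tag{3.6}$$
where the coefficients are evaluated on the characteristic. They are within $C\varepsilon$ of constants and have bounded derivatives in $s=\ln y$. Hence (3.5) gives
$$\big\langle J_\pm(x,y)-1\pm\alpha x\,\partial_yz_\pm(0,y)\big\rangle\le C\sqrt\varepsilon. \tag{3.7}$$
As $x\le X_\pm(y)$, we have $|\alpha x\,\partial_yz_\pm(0,y)|\le\frac12+O(\varepsilon)$. Thus $J_\pm\ge\frac13$ and $\langle J_\pm\rangle\le C_0$. Then (3.5) yields $\|z(x,\cdot)\|_*\le C_0$.

Estimate (3.7) remains true with $x=X_\pm(y)$. Indeed, the additional terms in the $s$-derivative of (3.6) are bounded pointwise, so they contribute $C\sqrt\varepsilon$. Let $\Sigma_\pm(s)$ be the $\sigma$-coordinate of $X_\pm(e^s)$. From $X_\pm'=J_\pm/(H'\mp\kappa\Lambda)$ we get
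$$\langle\Sigma_+'-1-\psi'\rangle+\langle\Sigma_-'-1+\phi'/\rho\rangle\le C\sqrt\varepsilon. \tag{3.8}$$

Now put $x=X_\pm(y)$ in (3.4), and differentiate up to twice in $s$. The integral terms are estimated as in (3.5). The upper limit produces the terms $\omega_\pm\partial_s^m(\ln\kappa\circ X_\pm)$ for $m=1,2$, in which $|\omega_\pm|\le C\varepsilon$. For $m=2$ it also produces products of two first derivatives, which are bounded pointwise. Therefore
$$\|\zeta_+\circ\Sigma_+-\psi\|_*+\|\zeta_-\circ\Sigma_--\phi\|_*\le C\sqrt\varepsilon. \tag{3.9}$$
With (3.8), this gives $\|z^{\rm sh}\|_*\le C_0$. Choosing $A_1=2C_0$, and then $\varepsilon$ small, closes the bootstrap.

**Arrival times.** The point $X_\pm(y)$ satisfies
$$\int_0^{X_\pm}H'\,dx=y\pm\int_0^{X_\pm}\kappa\Lambda\,dx.$$
By (3.1), replacing $H'$ by $1/M$ and $\kappa$ by $1$ costs $O(\varepsilon^{3/2}y^2)$. Moreover $\Lambda=1-\alpha(z_++z_-)+O(\varepsilon^2y^2)$.

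By (3.5), along $Y_\pm$ and up to an error $O(\varepsilon^{3/2}y)$, we have $z_\pm=z_\pm(0,y)$ and $z_\mp=z_\mp(0,y')$. Here $y'$ is the foot of the characteristic of the other family. It moves monotonically, with $|dy'/dx|\ge1/C$. So the integral of $z_\mp$ is also $O(\varepsilon^{3/2}y^2)$, by (3.1). We conclude that
$$|\Sigma_+-s-\psi|+|\Sigma_--s+\ell+\phi/\rho|\le C\sqrt\varepsilon\,\varepsilon(s). \tag{3.10}$$
By (3.8) and (3.10), the maps
$$I_+=(\mathrm{id}+\psi)\circ\Sigma_+^{-1},\qquad I_-=\Sigma_-\circ(\mathrm{id}-\ell-\phi/\rho)^{-1}$$
are near-identities. Now (3.2) follows from (3.9). ∎

## 4. Two trains of pulses with nearly the same forcing

From now on $\phi=-\theta z_-(0,e^s)$ takes values in $\mathbb R^2$, and $\psi=\mathsf T\phi$ by (2.5). Define
$$\mathcal O\phi=\mathcal B_1(\mathsf T\phi),\qquad \mathcal I\phi=(\mathcal B_{-1/\rho}\phi)(\cdot+\ell),\qquad F[\phi]=\mathcal I\phi+R\,\mathcal O\phi.$$
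By Lemmas 2.1 and 3.1, $F[\phi]$ determines the initial density to leading order. We look for $\phi^u\ne\phi^v$ with $F[\phi^u]\approx F[\phi^v]$.

The characteristics of $\phi^u$ on the two sides will return to the contact at almost the same times, which makes $\phi^u$ stable. Even so, we can prescribe the coefficients of the quadratic terms in the equation for $\phi^v-\phi^u$. We use them to balance the loss at the shocks.

Fix $N=48$. For $0<\eta<\frac1{10}$ and an $N$-periodic sequence $q_k$ near $1$, put
$$a_k^j=\frac1{q_k-\eta\mathbf n^j}\Big(\frac2{q_{k-1}+q_k}-\frac2{q_k+q_{k+1}}\Big),\qquad \mathbf a(q)=(a_{\rm ev},a_{\rm od})\in\mathbb R^2\times\mathbb R^2. \tag{4.1}$$
Here $a_{\rm ev}$ and $a_{\rm od}$ are the sums of $a_k$ over the even and the odd $k$ in one period.

**Lemma 4.1.** *There are sequences $\bar q$, arbitrarily close to the constant $1$, such that $\mathbf a(\bar q)=0$ and $\mathbf a$ is a submersion at $\bar q$.*

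*Proof.* Let $\mathbf A_i(x,y)$ be the value of $\mathbf a$ when $q_i=x$, $q_{i+1}=y$, and all other entries in a period equal $1$. It is a rational function, and depends on $i$ only through its parity.

For $y\neq1$ near $1$, exactly one of its four components has a pole at $x=\eta\mathbf n^j$. This is the $j$-th component of the sum with the parity of $i$, and the residue is $\frac2{1+\eta\mathbf n^j}-\frac2{y+\eta\mathbf n^j}\ne0$. So no nonzero linear form annihilates both $\partial_x\mathbf A_0$ and $\partial_x\mathbf A_1$ identically. By analyticity, these vectors span $\mathbb R^4$ as $(x,y)$ ranges over any neighborhood of $(1,1)$.

Choose four of them that form a basis. Place the four corresponding pairs $(x,y)$ at positions of the right parity, starting at $4$ or $5$, $9$ or $10$, $14$ or $15$, and $19$ or $20$. Put $\bar q_k=1$ for the other $k\in[0,N/2]$, and extend by $\bar q_{-k}=\bar q_k$.

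The contributions of separated pairs add, so $\mathbf a$ is a submersion at $\bar q$. The reflection $k\mapsto-k$ preserves parity and changes the sign of $\mathbf a$. Hence $\mathbf a(\bar q)=0$. ∎

Fix a smooth function $\mu$ on $\mathbb R$ such that $\mu'\le\frac{11}{10}$, $\mu(\xi)=\xi$ for large $|\xi|$, and $\mu(\xi)=\frac12(\xi\mp1)$ near $\xi=\pm1$. Given functions $g(\xi)$ and $Q_k(\xi)$, with $Q_{k+N}=Q_k$, define
$$q_k^j=Q_k'-g'\mathbf n^j,\qquad d_k^j=\frac{\mu Q_k'}{q_k^j},\qquad a_k^j=\frac1{q_k^j}\Big(\frac2{Q_{k-1}'+Q_k'}-\frac2{Q_k'+Q_{k+1}'}\Big).$$
This agrees with (4.1) where $g'=\eta$ and $Q_k'=q_k$.

**Lemma 4.2.** *There are $g,\ Q_k-\mathrm{id}\in C_c^\infty(-3,3)$, as small as we wish in $C^2$, and a nonzero $D\in C^6(\mathbb R;\mathbb R^2)$ supported in $[-1,1]$, such that*
$$4ND-\sum_{k\text{ odd}}d_kD'-\sum_{k\text{ even}}\mathsf T(d_k\mathsf TD')=\tfrac12\Big[a_{\rm od}(D')^2-\mathsf T\big(a_{\rm ev}(\mathsf TD')^2\big)\Big]. \tag{4.2}$$

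*Proof.* Choose $\eta$ small, and then $\bar q$ close to $1$ as in Lemma 4.1. Let $q(\mathbf a)$ be a smooth local right inverse of (4.1), with $q(0)=\bar q$. Fix $\chi_0\in C_c^\infty(-3,3)$ equal to $1$ on $[-2,2]$. For a small function $\mathbf a(\xi)$, compactly supported in $(-1,1)$, take
$$g=\eta\,\xi\chi_0,\qquad Q_k=\xi+\chi_0\int_0^\xi\big(q_k(\mathbf a(\xi'))-1\big)d\xi'.$$
On $[-1,1]$, equation (4.2) becomes
$$4ND-\mu\,\mathcal M(\mathbf a)D'=L(D')\mathbf a.$$
Here $\mathcal M(\mathbf a)$ is self-adjoint and close to $N$ times the identity, and $L(W):\mathbb R^4\to\mathbb R^2$ is linear and depends quadratically on $W$.

The map $L(W)$ is onto for every $W\ne0$. Indeed, all entries of $\mathsf T$ are nonzero, so either $W$ or $\mathsf TW$ has two nonzero components. Let $L^+(W)$ be a right inverse, smooth in $W\neq0$.

Let $\mathbf v$ be an eigenvector of $\mathcal M(0)$, with eigenvalue $N\bar m$, and put $\nu=8/\bar m$. We may assume $\nu>7$. Choose a smooth plane curve $D_*:(-1,1)\to\mathbb R^2$ with $D_*'\neq0$ everywhere and
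$$D_*(\xi)=(1\mp\xi)^\nu\,\mathbf v\qquad\text{near }\xi=\pm1.$$
Extend it by zero. Near $\pm1$ it satisfies $4ND_*=\mu\mathcal M(0)D_*'$.

Set $D=\Theta D_*$ and $\mathbf a=\Theta^{-1}L^+(D_*')\mathbf y$. The equation becomes
$$\mathbf y=4ND_*-\mu\,\mathcal M\big(\Theta^{-1}L^+(D_*')\mathbf y\big)D_*'.$$
On a compact subinterval of $(-1,1)$, and for large $\Theta$, this is a contraction at each point $\xi$. Its solution is smooth, with derivatives bounded uniformly in $\Theta$. By uniqueness it vanishes wherever $D_*$ has the explicit form above, so it extends by zero to the endpoints. Finally $\mathbf a=O(\Theta^{-1})$ in every $C^m$. ∎

We fix these functions once and for all. They do not depend on $\gamma$. We take them small enough that $(d_k^j)'\le\frac65$ and that the slope condition (4.6) below holds. In the rest of the paper $\delta$ is small, and constants $C$ are independent of $\gamma$ and $\varepsilon$ unless we say otherwise.

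**The first train.** Put
$$\tilde Q_k=Q_k+\delta\mu Q_k',\qquad P_k=\frac{Q_k+\tilde Q_{k-1}}{1+\rho},\qquad \hat\phi_k=(Q_k-P_k)\mathbf 1+g\,\mathbf n.$$
For large $|\xi|$ we have $P_k=\xi$ and $\hat\phi_k=0$. Moreover,
$$P_k+(\mathsf T\hat\phi_k)^j=Q_k-g\mathbf n^j,\qquad \rho P_{k+1}-\hat\phi_{k+1}^j=\tilde Q_k-g\mathbf n^j. \tag{4.3}$$
The map $\Gamma_k^j=(\tilde Q_k-g\mathbf n^j)^{-1}\circ(Q_k-g\mathbf n^j)$ equals $\xi/\rho$ for large $|\xi|$. On bounded sets, in every $C^m$,
$$\Gamma_k^j=\xi-\delta\,d_k^j+O(\delta^2). \tag{4.4}$$

Let $\varepsilon_k=\varepsilon\rho^k$, and let $K$ be a large integer. Define $\phi^u$ by
$$\phi^u\big(k\ell+\varepsilon_kP_k(\xi)\big)=\varepsilon_k\hat\phi_k(\xi),\qquad -K\le k\le-1,$$
and by zero away from these pulses. For small $\varepsilon$ the pulses are disjoint.

**The second train.** Let $E_k=\mathsf T(-\mathsf T)^kD$, and define $D_k^1$ by $D_0^1=0$ and
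$$D_{k+1}^1+\mathsf TD_k^1=4E_k-d_kE_k'+\tfrac12a_k(E_k')^2. \tag{4.5}$$
Multiply (4.5) by $(-\mathsf T)^{k+1}$ and sum over a period. The left side telescopes, and the right side sums to zero by (4.2). Hence $D_k^1$ is $N$-periodic in $k$.

Put $D_k=(-\mathsf T)^kD+\delta D_k^1\in C^5$, and define $\phi^v$ by
$$\phi^v\big(k\ell+\varepsilon_kP_k(\xi)\big)=\varepsilon_k\Big(\hat\phi_k+\delta\frac{D_k'}{P_k'}\Big)(\xi),\qquad -K\le k\le-1,$$
and by zero elsewhere. By our choices, for small $\delta$,
$$|(\phi^u)'|\le\tfrac14,\qquad|(\phi^v)'|\le\tfrac14. \tag{4.6}$$

## 5. A weighted $H^2$ distance and error estimates

We measure perturbations in the Lagrangian coordinates of $\phi^u$. On side $j$, pulse $k$ follows the straight characteristics
$$\Xi=P_k-r\hat\phi_k^j\quad(0\le r\le1/\rho)\ \text{ before the contact},\qquad \Xi=P_k+r(\mathsf T\hat\phi_k)^j\quad(0\le r\le1)\ \text{ after it}.$$
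For $k\notin[-K,-1]$ we take $\Xi=\xi$. At any stage of this motion, the *$k$-th density* of a function $h$ is
$$W_k^j(\xi)=\varepsilon_k^{-1}\,\Xi'(\xi)\,h^j\big(k\ell+\varepsilon_k\Xi(\xi)\big).$$
Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[-\frac\ell2,\frac\ell2]$ and supported in $[-\frac{3\ell}4,\frac{3\ell}4]$. With a small constant $\vartheta>0$, fixed in Lemma 5.2, set
$$\mathcal N(h)^2=\sup_k\int\chi(\varepsilon_k\xi)\big(|W_k|^2+\vartheta|W_k'|^2+\vartheta^2|W_k''|^2\big)\,d\xi.$$
We single out three stages:

- $\mathcal N_{\rm c}$ is the norm at the contact ($r=0$).
- $\mathcal N_{\rm arr}$ is the norm on arrival at the shock ($r=1$).
- $\mathcal N_{\rm dep}$ is the norm on departure from the shock ($r=1/\rho$), applied to $h(\cdot-\ell)$.

All our functions vanish for $s\ge1$. For them, each norm is equivalent to $\|\cdot\|_*$, with constants depending only on $\gamma$. The sets $\{\chi(s-k\ell)=1\}$ cover the line. So on the support of the weight, the $H^2$ and $W^{1,\infty}$ norms of $W_k$ are at most $C\mathcal N(h)$. At the contact both sides use the same map $P_k$, and therefore
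$$\mathcal N_{\rm c}(\mathsf Th)=\mathcal N_{\rm c}(h). \tag{5.1}$$

**Lemma 5.1** (propagation). *If $\mathcal N_{\rm c}(h)\le\delta$, then*
$$\mathcal N_{\rm arr}\big(\mathcal O(\phi^u+h)-\mathcal O\phi^u\big)\le\mathcal N_{\rm c}(h)+C\mathcal N_{\rm c}(h)^2.$$
*If $\mathcal N_{\rm dep}(h)\le\delta$, then $\mathcal I\tilde\phi=\mathcal I\phi^u+h$ has a unique solution $\tilde\phi$, and*
$$\mathcal N_{\rm c}(\tilde\phi-\phi^u)\le\mathcal N_{\rm dep}(h)+C\mathcal N_{\rm dep}(h)^2.$$

*Proof.* By (4.6) the Burgers flows involved are classical. If $f$ and $f+h$ solve Burgers' equation in a time variable $r$, then $h_r+(fh+\frac12h^2)_s=0$. In the Lagrangian coordinates of $f$ the linear term disappears, and each density solves
$$W_r+\Big(\frac{W^2}{2(\Xi')^2}\Big)_\xi=0. \tag{5.2}$$
The coefficient has bounded derivatives of all orders. Differentiate (5.2) up to twice, and integrate by parts in the top-order term. The $r$-derivative of each integral defining $\mathcal N^2$ is then at most $C\mathcal N^3$. Integrating over a time at most $1$, and using (5.1), proves both claims. ∎

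**Lemma 5.2** (reflection). *If $\vartheta$ is small enough and $h$ is supported in $[-K\ell,-2\ell]$, then*
$$\mathcal N_{\rm dep}(Rh)\le(1-\delta/2)\,\mathcal N_{\rm arr}(h).$$

*Proof.* Only the arrival densities $W_k$ with $-K\le k\le-2$ occur. By (4.3), the $(k+1)$-th departure density $\tilde W$ of $Rh$ satisfies
$$\tilde W\circ\Gamma_k=R\rho^{-2}\,\frac{W_k}{\Gamma_k'},\qquad R\rho^{-2}=1-4\delta+O(\delta^2). \tag{5.3}$$
The weights match exactly: $\chi(\varepsilon_{k+1}\Gamma_k(\xi))=\chi(\varepsilon_k\xi)$. By (4.4), $\Gamma_k'\ge1-\frac65\delta-C\delta^2$, and the higher derivatives of $\Gamma_k$ are $O(\delta)$.

For $m\le2$, the weighted $L^2$ norm of the $m$-th derivative is therefore multiplied by at most
$$R\rho^{-2}\sup(\Gamma_k')^{-m-1/2}\le1-4\delta+\tfrac52\cdot\tfrac65\,\delta+C\delta^2=1-\delta+C\delta^2,$$
up to $C\delta$ times the norms of the lower derivatives. These lower-order terms contribute at most $C\sqrt\vartheta\,\delta\,\mathcal N_{\rm arr}(h)$. We fix $\vartheta$ so that $C\sqrt\vartheta\le\frac14$. ∎

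Let $0\le\chi_K\le1$ be supported in $[-K\ell,-2\ell]$ and equal to $1$ on $[(1-K)\ell,-3\ell]$, with derivatives bounded independently of $K$.

**Lemma 5.3** (negligible errors). *Let $\mathcal N$ be any of the three norms, let $I$ be a near-identity, and let $\|h\|_*$ be bounded. Then*
$$\mathcal N(\chi_Kh)\le\mathcal N(h)+o(1),\qquad \mathcal N(h\circ I)\le\mathcal N(h)+o(1).$$
*If $f$ is one of $\mathcal I\phi^v$, $\mathcal O\phi^v$, $\mathcal O\phi^u$, then $f\circ I=f+o(1)$. All of this is uniform in $K$.*

*Proof.* In the variable $\xi$, the derivatives of $\chi_K$ and of the weight are $o(1)$. In the same variable $I$ becomes a map $\tilde I$ with
$$\|\tilde I-\mathrm{id}\|_\infty+\|\tilde I'-1\|_\infty+\|\tilde I''\|_{L^2}=o(1).$$
The first two claims follow from the chain rule, since $W$ and $W'$ are bounded. For the last claim we also use that the rescaled pulses of $f$ are bounded in $C^3$ and have bounded support. ∎

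**Lemma 5.4** (the two forcings nearly agree). *We have*
$$\mathcal N_{\rm dep}\big(\chi_K(F[\phi^v]-F[\phi^u])\big)\le C\delta^3+o(1).$$

*Proof.* At the contact, $\phi^v-\phi^u$ has densities $W_k=\delta D_k'$. These are $O(\delta)$ in $H^4$ and have bounded support. We expand (5.2) to second order.

If $J$ is affine on $[0,1]$, then $\int_0^1J^{-2}=1/(J(0)J(1))$. By (4.3), $\Xi'$ equals $q_k+O(\delta)$ both at the arrival of pulse $k$ and at the departure of pulse $k+1$. So, with errors measured in $H^2$,
$$W_k^{\rm arr}=\mathsf TW_k-\frac12\Big(\frac{(\mathsf TW_k)^2}{P_k'\,q_k}\Big)'+O(\delta^3),\qquad
W_{k+1}^{\rm dep}=W_{k+1}+\frac12\Big(\frac{W_{k+1}^2}{P_{k+1}'\,q_k}\Big)'+O(\delta^3).$$
Here $q_k=(q_k^1,q_k^2)$ and $P_k'=\frac12(Q_{k-1}'+Q_k')+O(\delta)$.

By (5.3) and (4.4), the $(k+1)$-th departure density of $F[\phi^v]-F[\phi^u]$ is
$$W_{k+1}^{\rm dep}+W_k^{\rm arr}-\delta\big[4\,\mathsf TW_k-(d_k\mathsf TW_k)'\big]+O(\delta^3).$$
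To leading order, $\mathsf TW_k=\delta E_k'$ and $W_{k+1}=-\delta E_k'$. The terms of order $\delta$ therefore cancel, and the density equals
$$\delta^2\Big(D_{k+1}^1+\mathsf TD_k^1-4E_k+d_kE_k'-\tfrac12a_k(E_k')^2\Big)'+O(\delta^3).$$
The bracket vanishes by (4.5). Lemma 5.3 accounts for the factor $\chi_K$. ∎

## 6. Proof of Theorem 2

We choose $\gamma_0$ so that $\delta$ is as small as required in Sections 4–6, and we fix $\gamma\in(1,\gamma_0)$. Then we take $\varepsilon$ small. No choice depends on $K$.

### 6.1. Step 1: The first solution defines the data

Let
$$\mathcal X=\big\{\phi^u+h:\ h\in H^2,\ \operatorname{supp}h\subset[-K\ell,0],\ \mathcal N_{\rm c}(h)\le\delta^{3/2}\big\}.$$
This set is convex, and compact in the uniform norm. By (4.6), Lemma 3.1 applies on both sides, with $\psi=\mathsf T\phi$, to every $\phi\in\mathcal X\cup\{\phi^v\}$. The constant $A$ depends only on $\gamma$.

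For such $\phi$, let $G[\phi](\sigma)=-\theta\,\mathcal G(z^{\rm sh})\in\mathbb R^2$. By Lemma 2.1, the two upstream volumes are determined pointwise by $G[\phi]$.

The quadratic remainder in $\mathcal G$ is $o(1)$. Indeed $|z^{\rm sh}|\le C\varepsilon$, and the only term in its derivatives without a factor $z^{\rm sh}$ is a product of two bounded first derivatives. So (3.2) gives
$$G[\phi]\circ I_-=\mathcal I\phi+R\,(\mathcal O\phi)\circ I+o(1),\qquad I=I_+\circ I_-. \tag{6.1}$$
For $\phi=\phi^v$, Lemma 5.3 then gives
$$G^*:=G[\phi^v]=F[\phi^v]+o(1). \tag{6.2}$$

### 6.2. Step 2: A second solution with the same data

For $\phi\in\mathcal X$, with its associated map $I_-$, define $\tilde\phi$ by
$$\mathcal I\tilde\phi=\mathcal I\phi^u+\chi_K\Big[\mathcal I\phi-\mathcal I\phi^u+(G^*-G[\phi])\circ I_-\Big]. \tag{6.3}$$
By (6.1), (6.2) and Lemma 5.3, the bracket equals
$$F[\phi^v]-F[\phi^u]-R\,(\mathcal O\phi-\mathcal O\phi^u)\circ I+o(1).$$
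By Lemmas 5.1–5.4, its product with $\chi_K$ has departure norm at most
$$(1-\delta/2)\,\delta^{3/2}+C\delta^3+o(1).$$
The second part of Lemma 5.1 shows that $\tilde\phi$ is well defined, and that
$$\mathcal N_{\rm c}(\tilde\phi-\phi^u)\le\delta^{3/2}-\tfrac12\delta^{5/2}+C\delta^3+o(1)\le\delta^{3/2}.$$
The last inequality holds for small $\delta$ and then small $\varepsilon$. The support of $\tilde\phi-\phi^u$ lies within $o(1)$ of $\operatorname{supp}\chi_K+\ell$, hence in $[-K\ell,0]$.

Thus $\phi\mapsto\tilde\phi$ maps $\mathcal X$ into itself. It is continuous in the uniform norm, by Lemma 3.1. Schauder's theorem gives a fixed point $\phi^\sharp\in\mathcal X$. Where $\chi_K=1$, (6.3) reads $(G^*-G[\phi^\sharp])\circ I_-=0$. Hence
$$G[\phi^\sharp]=G[\phi^v]\qquad\text{on }[(2-K)\ell,-4\ell]. \tag{6.4}$$

At the contact, the $k$-th density of $\phi^v-\phi^u$ is $\delta D_k'$. Its supremum is at least $c\delta$, with $c>0$ independent of $\gamma$, because $D\not\equiv0$. The densities of $\phi^\sharp-\phi^u$ are at most $C\delta^{3/2}$. So for small $\delta$ there is $c'>0$ such that
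$$\sup_{|s-k\ell|\le\ell/2}|\phi^\sharp-\phi^v|\ge c'\delta\,\varepsilon_k,\qquad -K\le k\le-1. \tag{6.5}$$

### 6.3. Step 3: Passing to the limit

In this step constants may depend on $\gamma$. For each $K$, the data $\phi^\sharp$ and $\phi^v$ give two pairs of half solutions satisfying (2.5). By Lemma 3.1, (3.1) and the equations, uniformly in $K$,
$$|p-1|+|w|\le C\varepsilon t,\qquad |\nabla(p,w)|\le C/t,$$
$$|\kappa-1|+|\tau_0-\bar\tau_0|\le C\varepsilon x,\qquad |\tau_0'|\le C/x,\qquad \mathrm{TV}(\kappa)+\mathrm{TV}(\tau_0)\le C\sqrt\varepsilon. \tag{6.6}$$
Away from the vertex of the wedge we also have uniform local $H^2$ bounds in $t$ and along the shock. Together with the equations, these give local compactness in $C^1$.

Let $K\to\infty$ along a subsequence. We obtain two pairs of half solutions, of class $C^1$ away from the vertex, which satisfy (2.5) and (6.6). By (6.4), their upstream volumes agree on an interval $(0,x_0)$. By (6.5), their traces at $x=0$ differ at arbitrarily small times.

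Let $\tau_0^1,\tau_0^2$ be the upstream volumes of the pair obtained from $\phi^v$. Define
$$\tau^0(x)=\begin{cases}\tau_0^1(-x),&x<0,\\4\tau_0^2(2x),&x>0,\end{cases}\qquad (\tau_-,w_-)=(\bar\tau_0,-w_0),\qquad(\tau_+,w_+)=(4\bar\tau_0,2w_0).$$
Statement (1) follows from (6.6) for small $\varepsilon$. For the Hölder bound on $0<x<x'$, use $|\tau_0'|\le C/x$ if $x'-x\le x^2$, and $|\tau_0-\bar\tau_0|\le C\varepsilon x$ otherwise.

Glue each pair by (2.4), and extend it beyond its shocks by the stationary state $(\tau^0(x),w_\pm,p_0)$. Call the results $u$ (from $\phi^\sharp$) and $v$ (from $\phi^v$). Choose $T$ so small that the shocks of the half solutions stay in $x<x_0$ for $t\le T$.

Both functions are classical solutions off three curves. Across $x=0$, the pressure and velocity are continuous. Across the two shocks, (2.1) holds with the same upstream state for $u$ and for $v$, and the shocks are compressive. The region between the shocks has width $O(t)$, so the initial data are attained. Hence $u$ and $v$ are entropy solutions with the same data, and (3) holds.

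Finally, $|\partial_x(p,w)|\le C/t$ on a region of width $O(t)$, and $\kappa$ and $\tau^0$ have bounded variation. So $u,v\in L^\infty(0,T;BV(\mathbb R))$. In both solutions $(p,w)$ is continuous between the shocks, and its traces at $x=0$ differ at arbitrarily small times. This proves (2). ∎
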